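\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoremOne}{Theorem 1}
\newtheorem*{TheoremTwo}{Theorem 2}
\newtheorem*{TheoremThree}{Theorem 3}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{BIP}{The birational isomorphism problem for quantum tori (BIP)}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Nr}{{\operatorname{Nr}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}

\begin{document}
\title[Birational isomorphism problem]{The birational isomorphism problem for quantum tori and twisted group algebras}
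\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two quantum tori with isomorphic division rings of fractions are isomorphic. This holds over any field and for arbitrary parameters. More generally, the division ring of fractions of a twisted group algebra of a finitely generated torsion-free nilpotent group determines the group and the cohomology class. In characteristic $0$ this remains true after tensoring with Weyl algebras.

We also determine when the division rings of two quantum tori become isomorphic after adjoining central variables, and we solve the analogous isomorphism problem for quadratic Poisson fields.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}
Let $F$ be a field and $q=(q_{ij})$ an $n\times n$-matrix over $F^*$ with $q_{ii}=1$ and $q_{ji}=q_{ij}^{-1}$. The \emph{quantum torus} defined by $q$ is the $F$-algebra generated by units $x_1,\ldots,x_n$ subject to
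\[x_ix_j=q_{ij}x_jx_i \ \ \text{for all} \ \ 1\le i,j\le n.\]
The quantum tori are exactly the twisted group algebras of the groups $\Z^n$. We write $F_q(x)$ for the division ring of fractions, and we view $q$ as the alternating form $q(a,b)=\prod_{i,j}q_{ij}^{a_ib_j}$ on $\Z^n$. Isomorphisms and Morita equivalences are $F$-linear unless stated otherwise.

In the quantum versions of the Gelfand--Kirillov conjecture the rings $F_q(x)$ play the role of the Weyl skew fields. The Weyl skew fields were classified by Gelfand and Kirillov \cite{GK}. For the rings $F_q(x)$, a monomial change of variables replaces $q$ by a $\GL_n(\Z)$-equivalent form. This leads to the following problem.

\begin{BIP}
Does $F_q(x)\cong F_r(x)$ imply that $q$ and $r$ are equivalent under $\GL_n(\Z)$, i.e.\ that the two quantum tori are isomorphic?
\end{BIP}

Positive answers are known under restrictions on the parameters. When $q$ is not a root of unity, Alev and Dumas \cite{AD} treated the quantum plane and Panov \cite{Panov} the case where all parameters are powers of $q$. Richard \cite{Richard02} treated simple quantum tori. For roots of unity, Lorenz \cite{Lorenz} found a determinant obstruction for the quantum plane, and Reichstein and Youssin \cite{RY} extended it to tensor products of such planes. To our knowledge the general case has remained open, cf.\ \cite{Richard02} and \cite[Section 5]{GL}.

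The same question can be asked for a twisted group algebra $F^\alpha G$ of any finitely generated torsion-free nilpotent group $G$. Denote by $Q(A)$ the division ring of fractions of a Noetherian domain $A$. Farkas, Schofield, Snider and Stafford \cite{FSSS} proved that $Q(FG)$ determines $G$. Lorenz \cite{Lorenz} studied division rings generated by finitely generated nilpotent groups. His results show that $Q(F^\alpha G)$ determines the algebra generated by $F^\alpha G$ \emph{over the center of $Q(F^\alpha G)$}. When this center is bigger than $F$, it remains to descend from the center to $F$.

Our main result carries out this descent. It also allows as a tensor factor the $m$-th Weyl algebra $W_m$ over $F$, where $W_0=F$. Skew fields which mix Weyl and quantum relations were studied in \cite{AD,Richard05}.

\begin{TheoremOne}
Let $G$ and $H$ be finitely generated torsion-free nilpotent groups, $\alpha\in Z^2(G,F^*)$ and $\beta\in Z^2(H,F^*)$. Let $m,m'\geq 0$, with $m=m'=0$ if $F$ has positive characteristic. Set $A=W_m\otimes_F F^\alpha G$ and $B=W_{m'}\otimes_F F^\beta H$. Then the following are equivalent.
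\begin{itemize}
\item[(a)] $Q(A)\cong Q(B)$.
\item[(b)] $A$ and $B$ are Morita equivalent.
\item[(c)] $A\cong B$.
\item[(d)] $m=m'$ and there is an isomorphism $\psi:H\rightarrow G$ with $\psi^*[\alpha]=[\beta]$.
\end{itemize}
\end{TheoremOne}

For free abelian groups this solves the (BIP). It also shows how much information is lost when central variables are adjoined. Set $\rad q=\{a\in\Z^n \mid q(a,\Z^n)=1\}$, and let $\Lambda_q$ be the group $\Z^n/\rad q$ with the form induced by $q$.

\begin{TheoremTwo}
Let $q$ and $r$ define quantum tori in $n$ variables over any field $F$.
\begin{itemize}
\item[(a)] $F_q(x)\cong F_r(x)$ if and only if there is $M\in\GL_n(\Z)$ such that $r(a,b)=q(Ma,Mb)$ for all $a,b\in\Z^n$.
\item[(b)] Let $s\geq 1$ and let $t_1,\ldots,t_s$ be central variables. Then $F_q(x)(t_1,\ldots,t_s)\cong F_r(x)(t_1,\ldots,t_s)$ if and only if $\Lambda_q$ and $\Lambda_r$ are isometric. The same holds for $s=0$ if $\Lambda_q$ can be generated by fewer than $n$ elements.
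\end{itemize}
\end{TheoremTwo}

For an alternating $n\times n$-matrix $\lambda$ over $F$, let $P_\lambda$ be the field $F(x_1,\ldots,x_n)$ with the Poisson bracket $\{x_i,x_j\}=\lambda_{ij}x_ix_j$. Goodearl and Launois \cite[Section 5]{GL} raised the isomorphism problem for these fields and solved it in several cases. We obtain the answer in general.

\begin{TheoremThree}
Over any field $F$, the Poisson $F$-algebras $P_\lambda$ and $P_\mu$ in $n$ variables are isomorphic if and only if $\mu=M^T\lambda M$ for some $M\in\GL_n(\Z)$.
\end{TheoremThree}

Part of our approach resembles the treatment of finite groups by Margolis and Schnabel \cite{MS}. They rewrite a twisted group algebra, along a central subgroup, in terms of twisted group algebras of the quotient over bigger fields \cite[Theorem 5.3]{MS}. They then compare the resulting fields and symbol algebras by means of norms. For us the central subgroup is free abelian and the bigger field is a rational function field. The roots of unity among the parameters are collected in one finite-dimensional division algebra, whose norm we use.

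To compare two group bases we use lowest terms in ordered groups, a technique taken from \cite{FSSS,Lorenz}. For $m=m'=0$, Proposition~\ref{prop:ModR} is essentially contained in \cite{Lorenz}. The descent to $F$ rests on an alternative. Either the lowest term map between the two group bases is injective, and then it is an isomorphism, or it has a kernel, and then it can be corrected by a homomorphism into the center.

In \S\ref{prelim} we set up lowest terms and prove a lifting lemma. In \S\ref{Structure} we describe the algebra over its center. Theorems 1, 2 and 3 are proved in \S\ref{ProofOne}, \S\ref{Tori} and \S\ref{Poisson} respectively.

\section{Preliminaries}\label{prelim}
Throughout, $G$ is a finitely generated torsion-free nilpotent group, and $F$ has characteristic $0$ whenever $m>0$. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$.

\subsection{Twisted group algebras of nilpotent groups}
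We use the following standard facts, see \cite{Segal,Passman}. The group $G$ is poly-$\Z$ and admits a total order invariant under left and right multiplication. The quotient $G/Z(G)$ is torsion-free. Roots in $G$ are unique, so an element which centralizes a subgroup of finite index is central. Subgroups of $G$ are finitely generated and Hopfian, and a subgroup of the same Hirsch length as $G$ has finite index.

The algebra $F^\alpha G$ has a basis $\{u_g\}_{g\in G}$ with $u_gu_h=\alpha(g,h)u_{gh}$. Its trivial units form a central extension
\[\hG=\{\lambda u_g \mid \lambda\in F^*,\ g\in G\}\]
of $G$ by $F^*$ with class $[\alpha]$. An isomorphism $\psi:H\rightarrow G$ satisfies $\psi^*[\alpha]=[\beta]$ if and only if it is induced by an isomorphism $\hH\rightarrow\hG$ which is the identity on $F^*$. In that case $F^\beta H\cong F^\alpha G$.

The algebra $A=W_m\otimes F^\alpha G$ is an iterated skew Laurent extension of $W_m$, hence a Noetherian domain. Set $D=Q(A)$. For a normal subgroup $N$ of $G$ we consider the division subrings
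\[Q_N=Q(F^\alpha N)\ \subseteq\ D_N=Q(W_m\otimes F^\alpha N)\]
of $D$. Both are normalized by $\hG$.

\subsection{Lowest terms}
Assume that $G/N$ is torsion-free and fix an invariant order on it. The subring $\bigoplus_{gN\in G/N}D_Nu_g$ of $D$ is graded by $G/N$, and its non-zero homogeneous elements form the group $D_N^*\hG$.

\begin{lemma}\label{lem:Lowest}
There is a group homomorphism $t_N:D^*\rightarrow D_N^*\hG$ which is the identity on $D_N^*\hG$ and has the following properties. Here $a,b\in D^*$, and $v_N(a)\in G/N$ denotes the degree of $t_N(a)$.
\begin{enumerate}
\item If $a+b\neq 0$, then $v_N(a+b)\geq\min\{v_N(a),v_N(b)\}$.
\item A non-empty sum of elements of $D^*$ with pairwise distinct values under $v_N$ is non-zero. Its image under $t_N$ is that of the summand of least value.
\item Either $a=t_N(a)$ or $v_N(a-t_N(a))>v_N(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a non-zero element $a$ of the graded ring let $t_N(a)$ be its non-zero component of least degree. This map is multiplicative, because the order is invariant and non-zero homogeneous elements are units. It therefore extends to $D^*$ by $t_N(as^{-1})=t_N(a)t_N(s)^{-1}$. The three properties are clear in the graded ring. They follow in $D$ after multiplying on the right by a common denominator.
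\end{proof}

We next remove the Weyl factor. Order the standard monomials $x^i\partial^j$ of $W_m$, where $i,j\in\Z_{\geq0}^m$, first by total degree and then lexicographically. For $0\neq a\in W_m\otimes Q_G$ let $w(a)=(i,j)$ be the exponent of the greatest monomial occurring in $a$, and let $\pi(a)\in Q_G^*$ be its coefficient. The product of two monomials is the monomial with the added exponents plus terms of smaller total degree. Hence we obtain group homomorphisms
\[w:D^*\rightarrow\Z^{2m} \ \ \text{and} \ \ \pi:D^*\rightarrow Q_G^*.\]
Here $\pi$ is the identity on $Q_G^*$, $\pi(D_N^*)=Q_N^*$ and $w(D_N^*)=\Z^{2m}$. Clearing denominators shows that elements with distinct values under $w$ are linearly independent over the center of $Q_G$. We set
\[\ell_N=\pi\circ t_N:\ D^*\rightarrow Q_N^*\hG.\]
This homomorphism is the identity on $Q_N^*\hG$, and $\ell_N(a)$ has degree $v_N(a)$. In particular, for $N=1$ we get a retraction $\ell_1:D^*\rightarrow\hG$.

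\subsection{A lifting lemma}
The following is a version of the known fact that redundant generating tuples of an abelian group are Nielsen equivalent.

\begin{lemma}\label{lem:Lift}
Let $X$ and $Y$ be free abelian groups of rank $n$, let $C\leq Y$, and let $f:X\rightarrow Y$ be a homomorphism with $f(X)+C=Y$. Assume that $Y/C$ can be generated by fewer than $n$ elements. Then there is a homomorphism $\theta:X\rightarrow C$ such that $f+\theta$ is an isomorphism.

The assumption on $Y/C$ holds in particular if $f$ is not injective.
\end{lemma}
\begin{proof}
The last statement is clear. Choose a basis $e_1,\ldots,e_n$ of $Y$ such that $C=\bigoplus_i d_i\Z e_i$, where $d_i\geq0$ and $d_1\mid d_2\mid\cdots\mid d_n$. The assumption gives $d_1=1$. Write $f=(f_1,\ldots,f_n)$. We may change $f_i$ by any element of $d_i\Hom(X,\Z)$, and this preserves $f(X)+C=Y$.

By descending induction on $i$ we make $(f_i,\ldots,f_n)$ surjective. Assume that $(f_{i+1},\ldots,f_n):X\rightarrow\Z^{n-i}$ is surjective. Its kernel $X_i$ is a direct summand of rank $i$, and it suffices to achieve $f_i(X_i)=\Z$. For $i=1$ this is possible because $f_1$ may be chosen freely.

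Let $i\geq2$ and choose $a\in X$ with $f(a)\equiv e_i \bmod C$. Then $d_i$ divides $f_j(a)$ for all $j>i$, so $a-d_ia'\in X_i$ for some $a'\in X$. As $f_i(a-d_ia')\equiv1\bmod d_i$, we get $f_i(X_i)+d_i\Z=\Z$. In a suitable basis of $X_i$ the restriction of $f_i$ is thus $(c,0,\ldots,0)$ with $\gcd(c,d_i)=1$. We can change it to $(c,d_i,0,\ldots,0)$, which is surjective.
\end{proof}

\section{Structure theorem over the center}\label{Structure}
Set
\[Z=\{g\in G \mid u_g \text{ is central in } F^\alpha G\},\qquad R=\{g\in G \mid g^e\in Z \text{ for some } e\geq1\}.\]
Then $Z\leq Z(G)$, and $Z(\hG)$ is the preimage of $Z$ in $\hG$. The group $R/Z$ is the torsion subgroup of $G/Z$. So $R/Z$ is finite and $G/R$ is torsion-free. Moreover $R\leq Z(G)$, since $G/Z(G)$ is torsion-free.

We fix invariant orders on $G/R$ and on $R$, and order $G$ lexicographically, comparing cosets first. This order is invariant as $R$ is central. We then have
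\begin{equation}\label{eq:Compatible}
v_R(a)=v_1(a)R \ \ \text{for all} \ \ a\in D^*,
\end{equation}
because this holds for all non-zero $a\in A$.

The algebra $F^\alpha Z$ is a commutative Laurent polynomial ring. Hence $K=Q_Z$ is a central subfield of $D$ whose transcendence degree over $F$ is the rank of $Z$. The first part of the next theorem is the analogue of \cite[Theorem 5.3]{MS}.

\begin{theorem}\label{th:Structure}
With the above notation the following hold.
\begin{enumerate}
\item $K\cdot F^\alpha G\cong K^\gamma(G/Z)$ for some $\gamma\in Z^2(G/Z,K^*)$. The division ring $Q_R=K\cdot F^\alpha R\cong K^\gamma(R/Z)$ has dimension $|R/Z|$ over $K$.
\item The center of $D$ is $K$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\sigma:G/Z\rightarrow G$ be a section. The elements $u_{\sigma(x)}$ form a basis of $F^\alpha G$ over $F^\alpha Z$, and hence of $K\cdot F^\alpha G$ over $K$. We can take $\gamma(x,y)=u_{\sigma(x)}u_{\sigma(y)}u_{\sigma(xy)}^{-1}$. The subalgebra $K\cdot F^\alpha R$ is a domain of finite dimension $|R/Z|$, so it is a division ring and equals $Q_R$.

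(2) The support of a central element of $F^\alpha G$ is a finite set which $G$ permutes by conjugation, preserving the order. So the support lies in $Z(G)$, and comparing coefficients shows that it lies in $Z$. Thus $F^\alpha G$ has center $F^\alpha Z$, and $K\cdot F^\alpha G$ has center $K$.

Let $m=0$ and let $c\neq0$ be central in $D$. By (1) the element $t_R(c)$ lies in $K\cdot F^\alpha G$, and it commutes with $t_R(\hG)=\hG$. Hence $t_R(c)\in K$ and $v_R(c)=1$. If the central element $c-t_R(c)$ were non-zero, it would have value $1$ as well, contradicting Lemma~\ref{lem:Lowest}(3). So $c\in K$.

Let $m>0$. As $W_m$ is central simple over $F$, the ring $S=W_m\otimes Q_G$ is simple, and its center is $K$ by the previous case. For $c$ central in $D$ the set $\{a\in S \mid ac\in S\}$ is a non-zero ideal of $S$. So $c\in S$ and therefore $c\in K$.
\end{proof}

For instance, if $G=\Z^2$ and $q_{12}$ is a root of unity of order $e$, then $R=G$, and $Q_R$ is the symbol algebra of degree $e$ over $K=F(x_1^e,x_2^e)$ with entries $x_1^e$ and $x_2^e$.

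\section{Proof of Theorem 1}\label{ProofOne}
Clearly (d) implies (c) and (c) implies (b). Morita equivalent Noetherian domains have Morita equivalent, and hence isomorphic, division rings of fractions \cite[Chapter 3]{MR}. So (b) implies (a).

For the rest of this section assume (a) and identify $Q(B)$ with $D$. Then $\hG$ and $\hH$ are subgroups of $D^*$ containing $F^*$. We write $u'_h$ for the basis elements of $F^\beta H$, and $Z_H$ and $R_H$ for the subgroups of $H$ defined as in \S\ref{Structure}. By Theorem~\ref{th:Structure} the center $K$ of $D$ is the field of fractions of both $F^\alpha Z$ and $F^\beta Z_H$. In particular $Z$ and $Z_H$ have the same rank.

The homomorphism $\ell_1:\hH\rightarrow\hG$ is the identity on $F^*$. It induces
\[f:H\rightarrow G, \ \ h\mapsto v_1(u'_h).\]
Since $\ell_1:D^*\rightarrow\hG$ is surjective, it maps $K^*$ into $Z(\hG)$. Hence
\begin{equation}\label{eq:Center}
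v_1(K^*)=Z,\qquad f(Z_H)\leq Z,\qquad f(R_H)\leq R.
\end{equation}
Interchanging $A$ and $B$ gives a homomorphism $f':G\rightarrow H$. Whatever we prove for $f$ also holds for $f'$.

\subsection{Comparing the groups modulo the center}
Set $E=Q(W_{m'}\otimes F^\beta R_H)\subseteq D$.

\begin{proposition}\label{prop:ModR}
The map $f$ induces an isomorphism $H/R_H\rightarrow G/R$, and $t_R$ induces an isomorphism of $K$-algebras $E\rightarrow D_R$.
\end{proposition}
\begin{proof}
\textit{Step 1: the map $H/R_H\rightarrow G/R$ is injective.} Otherwise its kernel meets the center of the nilpotent group $H/R_H$ non-trivially. So there is $h\in H\setminus R_H$ with $f(h)\in R$ and $[h,H]\leq R_H\leq Z(H)$. Replace $h$ by its $|R_H/Z_H|$-th power. Then still $h\notin R_H$, and now $[h,H]\leq Z_H$.

Let $y\in\hH$. The element $c=[u'_h,y]$ lies in $K^*$. By \eqref{eq:Compatible} the element $d=\ell_R(u'_h)$ lies in $Q_R^*$. Applying $\ell_R$ to $(u'_h)^y=u'_hc$ gives
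\[d^{\,\ell_R(y)}=dc.\]
Conjugation by $\ell_R(y)\in Q_R^*\hG$ is a $K$-algebra automorphism of $Q_R$. It therefore preserves the norm $\Nr:Q_R\rightarrow K$ given by the determinant of left multiplication. With $e=\dim_KQ_R$, which is finite by Theorem~\ref{th:Structure}, we obtain $\Nr(d)=\Nr(d)c^e$. Thus $[(u'_h)^e,y]=c^e=1$ for all $y\in\hH$. So $h^e\in Z_H$, contradicting $h\notin R_H$.

\textit{Step 2: $v_R$ is trivial on $E^*$.} By Step 1 for $f$ and $f'$, the groups $H/R_H$ and $G/R$ have the same Hirsch length. Hence $f(H)R$, and so also $f(H)Z$, has finite index in $G$.

Commutation defines a homomorphism from $\hH$ to the finite group $\Hom(R_H/Z_H,F^*)$. Its kernel $\hH_0$ centralizes $E$. So for $a\in E^*$ the element $\ell_1(a)$ centralizes $\ell_1(\hH_0)Z(\hG)$, a subgroup of finite index in $\hG$. It follows that $v_1(a)\in Z(G)$. Then $x\mapsto[\ell_1(a),x]$ is a homomorphism $\hG\rightarrow F^*$ with finite image, so a power of $\ell_1(a)$ is central in $\hG$. This means $v_1(a)\in R$, as claimed.

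\textit{Step 3: surjectivity.} A non-zero element of $B$ has the form $\sum_i a_iu'_{h_i}$, with $a_i\in E^*$ and the $h_i$ in distinct cosets of $R_H$. By Steps 1 and 2 the summands have distinct values under $v_R$. So Lemma~\ref{lem:Lowest}(2) shows that $t_R$ maps $B\setminus\{0\}$ into the group $t_R(E^*\hH)$. As $D=Q(B)$, we get
\[D_R^*\hG=t_R(D^*)=t_R(E^*)\,t_R(\hH).\]
Taking degrees shows that $H/R_H\rightarrow G/R$ is surjective. The elements of $\hH$ of value $1$ lie in $E^*$ by Step 1, so we also get $t_R(E^*)=D_R^*$.

Finally set $t_R(0)=0$ and let $a,b\in E$. The element $t_R(a+b)-t_R(a)-t_R(b)$ lies in $D_R$. By parts (1) and (3) of Lemma~\ref{lem:Lowest} it is zero or has value greater than $1$. Hence it is zero. So $t_R:E\rightarrow D_R$ is a surjective homomorphism of division rings, and it fixes $K$.
\end{proof}

\begin{lemma}\label{lem:Weyl}
We have $m=m'$.
\end{lemma}
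\begin{proof}
The $K$-algebra $S=W_{m'}\otimes_F Q(F^\beta R_H)$ is a finite module over $W_{m'}\otimes_F K$. So its Gelfand--Kirillov dimension over $K$ is $2m'$. Its division ring of fractions is $E$, and $w\circ t_R:E^*\rightarrow\Z^{2m}$ is surjective by Proposition~\ref{prop:ModR}.

Hence $S$ contains elements $a_1,\ldots,a_{2m}$ with linearly independent values under $w\circ t_R$. The products $a_1^{i_1}\cdots a_{2m}^{i_{2m}}$ have distinct values, so they are linearly independent over $K$. This gives $2m\leq2m'$, and equality follows by symmetry.
\end{proof}

\begin{lemma}\label{lem:ModZ}
The map $f$ induces an isomorphism $H/Z_H\rightarrow G/Z$.
\end{lemma}
\begin{proof}
Let $h\in R_H$ with $f(h)\in Z$. For $y\in\hH$ the commutator $[u'_h,y]$ lies in $F^*$, because $h\in Z(H)$. Therefore
\[[u'_h,y]=\ell_1([u'_h,y])=[\ell_1(u'_h),\ell_1(y)]=1,\]
and $h\in Z_H$. So $f$ embeds $R_H/Z_H$ in $R/Z$. By symmetry these finite groups have the same order, and the embedding is onto. The claim now follows from Proposition~\ref{prop:ModR}.
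\end{proof}

\subsection{Descent to the base field}
Let $I_G/G'$ and $I_H/H'$ be the torsion subgroups of $G/G'$ and $H/H'$.

\begin{lemma}\label{lem:Isolator}
The map $f$ restricts to an isomorphism $I_H\rightarrow I_G$. The free abelian groups $H/I_H$ and $G/I_G$ have the same rank.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ModZ} we have $G=f(H)Z$ with $Z$ central, so $f(H')=G'$. Likewise $f'(G')=H'$. As $H'$ is Hopfian, $f'f$ and hence $f$ is injective on $H'$. Since $H$ is torsion-free, $f$ is then injective on $I_H$. We have $f(I_H)\leq I_G$, so $|I_H:H'|\leq|I_G:G'|$. By symmetry equality holds, and $f(I_H)=I_G$.

The groups $G$ and $H$ have the same Hirsch length, because $G/Z\cong H/Z_H$ and $Z$ and $Z_H$ have the same rank. This gives the second statement.
\end{proof}

\textit{Proof of Theorem 1:} By Lemma~\ref{lem:Weyl} it remains to find an isomorphism $\hH\rightarrow\hG$ which is the identity on $F^*$.

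\textbf{Case 1:} $f$ is injective.

By Lemma~\ref{lem:Lowest}(2) the map $v_1$ sends every non-zero element of $F^\beta Z_H$ into $f(Z_H)$. As $K$ is the field of fractions of this ring, \eqref{eq:Center} gives $Z=v_1(K^*)=f(Z_H)$. Together with Lemma~\ref{lem:ModZ} this shows that $f$ is surjective. So $\ell_1:\hH\rightarrow\hG$ is the desired isomorphism.

\textbf{Case 2:} $f$ is not injective.

Set $X=H/I_H$ and $Y=G/I_G$, and let $C$ be the image of $Z$ in $Y$. By Lemma~\ref{lem:Isolator} the groups $X$ and $Y$ have the same rank, and the induced map $\bar f:X\rightarrow Y$ is not injective. By Lemma~\ref{lem:ModZ} we have $\bar f(X)+C=Y$. So Lemma~\ref{lem:Lift} provides $\theta:X\rightarrow C$ such that $\bar f+\theta$ is an isomorphism.

As $X$ is free abelian and $Z(\hG)$ maps onto $C$, we can lift $\theta$ to a homomorphism $\hat\theta:X\rightarrow Z(\hG)$. Denote by $\bar y$ the image of $y\in\hH$ in $X$, and define
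\[\Psi:\hH\rightarrow\hG, \ \ y\mapsto\ell_1(y)\,\hat\theta(\bar y).\]
This is a homomorphism, since $\hat\theta$ takes central values, and it is the identity on $F^*$. The induced map $H\rightarrow G$ agrees with $f$ on $I_H$, so it maps $I_H$ isomorphically onto $I_G$. On the quotients it induces the isomorphism $\bar f+\theta$. Hence $\Psi$ is an isomorphism. \hfill\qed

\begin{remark}
Nilpotency cannot be weakened to supersolvability. Let $F$ have characteristic different from $2$, and let $G=\langle y,t \mid y^t=y^{-1}\rangle$. The element $z=(y-1)(y+1)^{-1}$ satisfies $F(z)=F(y)$ and $z^t=-z$. So $Q(FG)$ is also the division ring of fractions of a twisted group algebra of $\Z^2$.
\end{remark}

\section{Quantum tori and proof of Theorem 2}\label{Tori}
\textit{Proof of Theorem 2:} (a) Assume $F_q(x)\cong F_r(x)$. By Theorem 1 there is an isomorphism between the groups of trivial units of the two tori which is the identity on $F^*$. It induces some $M\in\GL_n(\Z)$. As it preserves commutators, $r(a,b)=q(Ma,Mb)$. The converse follows by a monomial change of variables.

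(b) The ring $F_q(x)(t_1,\ldots,t_s)$ belongs to the form $\tilde q$ on $\Z^{n+s}$ which extends $q$ and has the new basis vectors in its radical. Clearly $\Lambda_{\tilde q}=\Lambda_q$. So by (a) an isomorphism of the division rings yields an isometry $\Lambda_r\rightarrow\Lambda_q$.

Conversely, an isometry lifts to an endomorphism $f$ of $\Z^{n+s}$ with $\tilde r(a,b)=\tilde q(f(a),f(b))$ and $f(\Z^{n+s})+\rad\tilde q=\Z^{n+s}$. Under either hypothesis in (b), the group $\Lambda_q$ is generated by fewer than $n+s$ elements. By Lemma~\ref{lem:Lift} we can make $f$ an automorphism by adding a map into $\rad\tilde q$. This does not affect the identity between the forms, so (a) applies. \hfill\qed

\medskip
The next example combines a parameter of infinite order with a root of unity, and its center is not the base field.

\begin{example}
Let $\zeta\in\C$ be a primitive $5$-th root of unity. For $j\in\{1,2\}$ let $D_j$ be the division ring of the complex quantum torus in four variables with
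\[x_1x_2=2\,x_2x_1,\qquad x_3x_4=\zeta^jx_4x_3,\]
where all other pairs of generators commute.

The vectors on which the form takes only values of finite order make up the subgroup $\Z e_3\oplus\Z e_4$. An equivalence between the two forms would preserve this subgroup and act on it with determinant $\pm1$. As $\zeta^2\neq\zeta^{\pm1}$, Theorem 2(a) gives $D_1\not\cong D_2$.

On the other hand, in both cases $\Lambda=\Z^2\oplus(\Z/5\Z)^2$, and doubling $e_3$ gives an isometry. So $D_1(t)\cong D_2(t)$ by Theorem 2(b). Moreover $D_1$ and $D_2$ are isomorphic as rings, through an automorphism of $\C$ with $\zeta\mapsto\zeta^2$, as in the proof of \cite[Theorem 3.1]{MS}. Hence $F$-linearity is needed in Theorems 1 and 2.
\end{example}

\section{Poisson fields and proof of Theorem 3}\label{Poisson}
\textit{Proof of Theorem 3:} If $\mu=M^T\lambda M$, then a monomial change of variables gives an isomorphism. Conversely, assume that $P=P_\lambda$ is also generated by algebraically independent elements $y_1,\ldots,y_n$ with $\{y_i,y_j\}=\mu_{ij}y_iy_j$. We view $\lambda$ and $\mu$ as alternating $F$-valued forms on $\Z^n$, and set $\Lambda=\Z^n/\rad\lambda$ and $\Lambda'=\Z^n/\rad\mu$.

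Let $v:P^*\rightarrow\Z^n$ be the map $v_1$ of Lemma~\ref{lem:Lowest} for the group algebra $F[x_1^{\pm1},\ldots,x_n^{\pm1}]$, written additively. The elements of positive value, together with $0$, form an additive group $\mathfrak m$ with $\mathfrak m\cap F=0$. For $a,b\in P^*$ we have
\begin{equation}\label{eq:Bracket}
\frac{\{a,b\}}{ab}\equiv\lambda(v(a),v(b))\mod\mathfrak m.
\end{equation}
Indeed, for Laurent polynomials this follows by comparing lowest terms. It extends to $P^*$ because both sides turn products in either variable into sums.

Define $f:\Z^n\rightarrow\Z^n$ by $f(s)=v(y^s)$. By \eqref{eq:Bracket} we have $\mu(s,t)=\lambda(f(s),f(t))$. If $s\in\rad\mu$, then $y^s$ is Poisson central, and \eqref{eq:Bracket} gives $f(s)\in\rad\lambda$. So $f$ induces an injective map $\Lambda'\rightarrow\Lambda$ which preserves the forms. By symmetry there is such a map $\Lambda\rightarrow\Lambda'$. Let $\varepsilon:\Lambda\rightarrow\Lambda$ be the composition.

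We claim that $\varepsilon$ is surjective. In positive characteristic $\Lambda$ is finite and this is clear. In characteristic $0$ the group $\Lambda$ is free abelian and $\varepsilon$ is invertible on $\Q\otimes\Lambda$. Let $U\leq F$ be the additive group generated by the $\lambda_{ij}$, and set
\[\Lambda^\sharp=\{s\in\Q\otimes\Lambda \mid \lambda(s,\Lambda)\subseteq U\}.\]
This group embeds in $\Hom(\Lambda,U)$, so it is finitely generated. For $s,t\in\Lambda$ and $k\geq0$ we have $\lambda(\varepsilon^{-k}s,t)=\lambda(s,\varepsilon^kt)\in U$. Hence the chain $\Lambda\leq\varepsilon^{-1}\Lambda\leq\varepsilon^{-2}\Lambda\leq\cdots$ lies in $\Lambda^\sharp$ and becomes stationary. So $\varepsilon\Lambda=\Lambda$, which proves the claim. It follows that $f(\Z^n)+\rad\lambda=\Z^n$.

If $f$ is injective, then by Lemma~\ref{lem:Lowest}(2) every non-zero Laurent polynomial in the $y_i$ has its value in $f(\Z^n)$. Then $f(\Z^n)=v(P^*)=\Z^n$, and we take $M=f$. Otherwise Lemma~\ref{lem:Lift} gives $\theta:\Z^n\rightarrow\rad\lambda$ such that $M=f+\theta$ is invertible. In both cases $\mu=M^T\lambda M$. \hfill\qed

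\end{document}
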